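\documentclass{amsart}

\usepackage{amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Maximal regularity for arbitrary boundary conditions]{Boundary layers and maximal regularity for arbitrary boundary conditions}
\author{Claude}
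\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider differential operators of order $m$ with continuous top-order coefficients in a cube, a finite cylinder or any other bounded Lipschitz domain. The boundary conditions are arbitrary: the domain of the $L^p$-realization may be any space between the test functions and $W^{m,p}$. We show that such an operator has maximal regularity as soon as it generates an analytic semigroup. This holds for values in any UMD space, and for finite systems we also obtain a bounded $H^\infty$-calculus. Both statements follow from a theorem on realizations in arbitrary open sets. The result is sharp in the Sobolev scale: for $p\ne2$ we construct boundary conditions for the Laplacian in a rectangle which give an analytic semigroup and $W^{s,p}$-regularity for every $s<2$, but no maximal regularity.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
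\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

This paper is concerned with parabolic boundary value problems
\begin{equation}\label{problem}
\begin{aligned}
 u_t+\cA(x,D)u&=f\quad (t\in(0,T),\ x\in\Omega),\\
 u(t,\cdot)&\in\cD\quad (t\in(0,T)),\\
 u(0,\cdot)&=0.
\end{aligned}
\end{equation}
Here $\Omega\subset\R^n$ is a bounded Lipschitz domain and $u$ takes values in a UMD space $F$. The operator $\cA(x,D)=\sum_{|\alpha|\le m}a_\alpha(x)D^\alpha$ has bounded $\cL(F)$-valued coefficients, and those of top order are continuous in $\overline\Omega$. The boundary conditions are encoded in the linear space $\cD$, of which we only require
\begin{equation}\label{between}
 C_c^\infty(\Omega,F)\subset\cD\subset W^{m,p}(\Omega,F),
\end{equation}
where $1<p<\infty$. The conditions may change from one face of $\Omega$ to the next, and they may couple different faces, as periodic conditions do. They need not be local or come from a sesquilinear form. We write $A$ for the operator $\cA(x,D)$ in $L^p(\Omega,F)$ with domain $\cD$.

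There are two reasons for working in this generality. The first is the case of a finite cylinder $\Omega=(0,2\pi)^k\times V$. Denk and Nau \cite{DN} prove maximal regularity in such domains by means of Fourier series. They assume that the operator splits according to the two factors, that the conditions on the cube are $\nu$-periodic or can be reduced to such by reflection, and that $F$ has Pisier's property $(\alpha)$. For other operators and boundary conditions there is in general no formula for the resolvent near the edges from which the required $\cR$-bounds could be read off.

The second reason is the question, going back to Brezis, whether every generator of an analytic semigroup in $L^p$ has maximal regularity. For abstract operators and $p\ne2$, Kalton and Lancien \cite{KL} showed that the answer is negative; see also the survey \cite{Fackler}. By the theorem of Weis \cite{Weis}, what is needed is $\cR$-boundedness of the resolvent in place of boundedness. One may ask whether a choice of boundary conditions can ever separate these two properties.

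The central result of the paper, Theorem~\ref{main}, says that this cannot happen within the class \eqref{between}:
\[
 -A\text{ generates an analytic semigroup}\quad\Longleftrightarrow\quad A\text{ has maximal regularity}.
\]
If $\dim F<\infty$, both properties are equivalent to a bounded $H^\infty$-calculus of angle less than $\frac\pi2$ for a shift of $A$. Only one exponent $p$ is involved, and property $(\alpha)$ is not used. The theorem does not decide which boundary conditions lead to an analytic semigroup. It shows that the classical resolvent estimate is all that has to be checked.

As a consequence, finite parameter-elliptic systems with general boundary conditions have a bounded $H^\infty$-calculus if the top-order coefficients are merely continuous (Corollary~\ref{dhp}). Theorem~\ref{opvalued} characterizes maximal regularity for $P(D)+\Lambda$ in a cube or Lipschitz domain, where $\Lambda$ is an unbounded operator which need not commute with the boundary conditions. For the model problems at edges and corners, maximal regularity is equivalent to unique solvability of the resolvent equation on a half circle (Theorem~\ref{cone}).

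All of this is derived from Theorems~\ref{comparison} and \ref{general}, which hold in arbitrary open sets. They allow singular coefficients and replace $W^{m,p}$-regularity by a much weaker non-concentration condition on the resolvent. Some condition of this kind is needed. In Theorem~\ref{counter} we show that the above equivalence fails for the Laplacian in a rectangle if $W^{2,p}$ in \eqref{between} is replaced by $\bigcap_{s<2}W^{s,p}$.

The main tool is a decomposition into boundary layers. We split $\lambda(\lambda+A)^{-1}$ into an interior parametrix and a remainder $G(\lambda)$. We then show that $G(\lambda)$ is concentrated, both in its argument and in its values, at distance about $|\lambda|^{-1/m}$ from the boundary. Since $L^p$ is the $\ell^p$-sum of the dyadic layers, norm bounds for such a family already imply $\cR$-bounds and bounds for the Dunford integral. The delicate point is that $G(\lambda)f$ must be small if $f$ is supported much closer to the boundary than $|\lambda|^{-1/m}$. This is a regularity property of the adjoint problem, about which nothing is assumed. Proposition~\ref{localization} derives it by averaging the resolvent over many intermediate scales.

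For smooth domains and Lopatinskii--Shapiro conditions, the resolvent estimate is due to Agmon \cite{Agmon}. Seeley \cite{Seeley} proved boundedness of the imaginary powers by splitting the resolvent into an interior part and a boundary part, and our decomposition follows this idea. In \cite{DHP} one finds $\cR$-sectoriality for continuous top-order coefficients and UMD-valued functions. The $H^\infty$-calculus is obtained in \cite{DDHPV} and \cite{KKW} for H\"older continuous top-order coefficients. For continuous coefficients in the absence of a boundary it is due to Duong and Simonett \cite{DS}, whose theorem we use in the interior.

The approach of \cite{DN} to cylinders builds on the multiplier theorem of Arendt and Bu \cite{AB}. Split operators in products of domains are treated in \cite{NS}, and operator-valued problems in an interval in \cite{FSY}. Conical points are studied in \cite{CSS} and degenerate boundary conditions in \cite{KS}, in both cases through the pseudodifferential structure of the resolvent. The use of dyadic layers for $L^p$-estimates near edges goes back at least to Maz'ya and Plamenevskii \cite{MP}.

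There are also general criteria which do not use a formula for the resolvent. Those based on kernel or off-diagonal bounds (\cite{HP}, \cite{BK}, and, for rough domains, \cite{Egert}, \cite{Tolksdorf}) extrapolate the desired property from $L^2$. The comparison theorems of \cite{KKW} give an $H^\infty$-calculus from a form of $\cR$-sectoriality together with information on fractional domain spaces. Closest in spirit to our result is the theorem of Dore \cite{Dore99} that an invertible sectorial operator always has a bounded $H^\infty$-calculus in its real interpolation spaces. To our knowledge, it has not been shown before that for boundary value problems the same happens in $L^p$ itself.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Boundary layers and $\cR$-boundedness}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Throughout, $F\ne\{0\}$ is a complex Banach space, $1<p<\infty$, $m\in\N$, and $\Omega\subset\R^n$ is open and nonempty. We put $\Sigma_\phi:=\{z\in\C\setminus\{0\}:|\arg z|<\phi\}$ and $\overline\Sigma_0:=[0,\infty)$. The letters $c$ and $C$ denote positive constants which may change from line to line.

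\begin{definition}
Let $X$ be a Banach space. The $\cR$-bound $\cR(\mathcal T)$ of a family $\mathcal T\subset\cL(X)$ is the smallest $C\in[0,\infty]$ such that
\[
 \mathbb E\Big\|\sum_j\varepsilon_jT_jx_j\Big\|^p\le C^p\,\mathbb E\Big\|\sum_j\varepsilon_jx_j\Big\|^p
\]
for all finite sequences $T_j\in\mathcal T$ and $x_j\in X$, where the $\varepsilon_j$ are independent symmetric random signs. If it is finite, $\mathcal T$ is called $\cR$-bounded.
\end{definition}

\begin{lemma}\label{Rfacts}
a) The $\cR$-bound is submultiplicative and subadditive, also for strongly convergent series. The multiplications in $L^p(\Omega,F)$ by scalar functions of modulus at most $1$ have $\cR$-bound at most $2$ (contraction principle).

b) Let $U\subset\C$ be open, $K\subset U$ compact, and $W\colon U\to\cL(X)$ holomorphic. Then $\cR(W(K))\le C\sup_U\|W\|$, where $C$ depends only on $K$ and $U$.
\end{lemma}

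For a) see \cite[Section~3]{DHP}. For b), cover $K$ by finitely many discs whose doubles lie in $U$, and apply a) to the Taylor series.

\begin{definition}
A closed injective operator $A$ in $X$ with dense domain and dense range is called sectorial if $\{\lambda(\lambda+A)^{-1}:\lambda\in\Sigma_{\pi-\theta}\}$ exists and is bounded for some $\theta\in(0,\pi)$. It is $\cR$-sectorial if this family is $\cR$-bounded. The infima of the admissible $\theta$ are denoted by $\phi_A$ and $\phi_A^\cR$.

Let $\psi>\phi_A$, and let $H_0^\infty(\Sigma_\psi)$ consist of the holomorphic functions with $|h(z)|\le C\min\{|z|,|z|^{-1}\}^s$ for some $s>0$. For these one sets
\begin{equation}\label{dunford}
 h(A):=\frac1{2\pi i}\int_{\partial\Sigma_\vartheta}h(z)(z-A)^{-1}\,dz\quad(\phi_A<\vartheta<\psi).
\end{equation}
If $\|h(A)\|\le C\|h\|_\infty$ for all such $h$, then $A$ has a bounded $H^\infty$-calculus. The infimum of the admissible $\psi$ is denoted by $\phi_A^\infty$.

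Finally, $A$ has maximal regularity if it is closed and densely defined and if, for all $T<\infty$, $1<q<\infty$ and $f\in L^q((0,T),X)$, the problem $u_t+Au=f$, $u(0)=0$, has a unique solution in $W^{1,q}((0,T),X)\cap L^q((0,T),D(A))$.
\end{definition}

We will use the following known facts. Recall that $L^p(\Omega,F)$ is a UMD space whenever $F$ is.

\begin{theorem}\label{known}
Let $X$ be a UMD space.

a) {\rm(\cite{Dore93})} If $A$ has maximal regularity, then $-A$ generates an analytic semigroup.

b) {\rm(\cite[Theorem~4.2]{Weis})} Let $-A$ generate an analytic semigroup. Then each of the following is equivalent to maximal regularity: $\{\lambda(\lambda+A)^{-1}:\Re\lambda\ge\delta\}$ is $\cR$-bounded for some $\delta>0$; $A+\delta$ is $\cR$-sectorial of angle less than $\frac\pi2$ for some $\delta\ge0$. A sectorial operator is $\cR$-sectorial of angle less than $\frac\pi2$ if and only if its semigroup is analytic and $\cR$-bounded in some sector.

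c) {\rm(\cite[Theorems~5.3 and 6.3]{KW})} Let $A$ have a bounded $H^\infty$-calculus. Then $A$ is $\cR$-sectorial with $\phi_A^\cR=\phi_A^\infty$. If $B$ is $\cR$-sectorial, the resolvents of $A$ and $B$ commute, and $\phi_A^\infty+\phi_B^\cR<\pi$, then $A+B$ is closed on $D(A)\cap D(B)$.
\end{theorem}

Now let $d\colon\Omega\to(0,\infty)$ be measurable. The reader may think of the distance to the boundary. For $\mu>0$ let $E(\mu)$ be the multiplication in $L^p(\Omega,F)$ by the characteristic function of $\{d\le\mu^{-1/m}\}$, and put
\[
 E'(\mu):=1-E(\mu),\qquad \Pi_k:=E(2^k)E'(2^{k+1})\quad(k\in\Z).
\]
Then $\|f\|^p=\sum_k\|\Pi_kf\|^p$. For $\epsilon>0$ the function $\kappa_\epsilon(r):=\min\{r,r^{-1}\}^\epsilon$ satisfies
\begin{equation}\label{kappa}
 \sup_{r>0}\sum_{k\in\Z}\kappa_\epsilon(2^kr)<\infty,\qquad\int_0^\infty\kappa_\epsilon(r)\,\frac{dr}r<\infty.
\end{equation}

\begin{lemma}\label{layer}
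Let $G\colon\Sigma_\sigma\to\cL(L^p(\Omega,F))$ be holomorphic, and assume that for some $\epsilon>0$
\begin{equation}\label{layerest}
 \|\Pi_kG(\lambda)\|+\|G(\lambda)\Pi_k\|\le C\kappa_\epsilon(2^{-k}|\lambda|)\quad(\lambda\in\Sigma_\sigma,\ k\in\Z).
\end{equation}

a) If $\Gamma\subset\Sigma_\sigma$ is a ray starting at $0$ and $h\in L^1(\Gamma,|d\lambda|/|\lambda|)$ is bounded, then
\[
 \Big\|\int_\Gamma h(\lambda)G(\lambda)\,\frac{d\lambda}\lambda\Big\|\le C\|h\|_\infty.
\]

b) The set $G(\Sigma_{\sigma'})$ is $\cR$-bounded for every $\sigma'<\sigma$.
\end{lemma}

\begin{proof}
Taking the geometric mean of the two bounds in \eqref{layerest}, we get
\begin{equation}\label{matrix}
 \|\Pi_kG(\lambda)\Pi_l\|\le C\kappa_{\epsilon/2}(2^{-k}|\lambda|)\,\kappa_{\epsilon/2}(2^{-l}|\lambda|).
\end{equation}

a) Denote the integral by $H$. By \eqref{matrix} and \eqref{kappa}, all row sums and column sums of the matrix $(\|\Pi_kH\Pi_l\|)_{k,l}$ are at most $C\|h\|_\infty$. By Schur's test, its norm in $\ell^p(\Z)$ has the same bound, and this norm dominates $\|H\|$.

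b) For $a,b\in\Z$ and $z\in U:=\{z\in\Sigma_\sigma:\frac12<|z|<4\}$ we set
\[
 W_{a,b}(z):=\sum_{j\in\Z}\Pi_{j+a}G(2^jz)\Pi_{j+b}.
\]
Different summands act on different layers and map into different layers. Hence the series converges strongly, and by \eqref{matrix} its partial sums have norm at most $C2^{-\epsilon(|a|+|b|)/2}$. So $W_{a,b}$ is holomorphic and satisfies the same bound. Every $\lambda\in\Sigma_{\sigma'}$ has the form $2^jz$ with $z\in K:=\{z\in\overline\Sigma_{\sigma'}:1\le|z|\le2\}$, and
\[
 G(2^jz)=\sum_{a,b\in\Z}\Pi_{j+a}W_{a,b}(z).
\]
By Lemma~\ref{Rfacts}, the family $\{\Pi_kW_{a,b}(z):k\in\Z,\ z\in K\}$ has $\cR$-bound at most $C2^{-\epsilon(|a|+|b|)/2}$. Summation over $a$ and $b$ gives the assertion.
\end{proof}

\begin{definition}
Let $A$ be sectorial in $L^p(\Omega,F)$ and $T(\lambda):=\lambda(\lambda+A)^{-1}$. We say that $A$ satisfies the non-concentration condition if
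\begin{equation}\tag{N}\label{N}
 \omega(t):=\sup_{\lambda>0}\|E(t\lambda)T(\lambda)\|\longrightarrow0\quad(t\to\infty).
\end{equation}
\end{definition}

Thus \eqref{N} asks that $T(\lambda)f$ has little mass where $d$ is much smaller than $\lambda^{-1/m}$. It prescribes no rate, and it says nothing about $T(\lambda)E(t\lambda)$. The next result supplies both.

\begin{proposition}\label{localization}
Let $A$ be sectorial in $L^p(\Omega,F)$ and satisfy \eqref{N}, and let $\theta\in(\phi_A,\pi)$. Assume that $T=S+G$ in $\Sigma_{\pi-\theta}$, where $S$ is bounded, and that for all $\lambda\in\Sigma_{\pi-\theta}$ and $\mu>0$
\begin{gather}
 \|E(\mu)S(\lambda)\|+\|S(\lambda)E(\mu)\|\le C|\lambda|/\mu,\label{S1}\\
 E(2^m\mu)S(\lambda)E'(\mu)=E'(\mu)S(\lambda)E(2^m\mu)=0,\label{S2}\\
 \|E'(\mu)G(\lambda)\|+\|G(\lambda)E'(\mu)\|\le C(\mu/|\lambda|)^{1/m}.\label{G1}
\end{gather}
Then $G$ satisfies \eqref{layerest} in $\Sigma_{\pi-\theta}$ for some $\epsilon>0$.
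\end{proposition}

\begin{proof}
We begin with two consequences of sectoriality. From $(1-T(\mu))T(\lambda)=\frac\lambda\mu T(\mu)(1-T(\lambda))$ we obtain
\begin{equation}\label{resid}
 \|T(\lambda)-T(\mu)T(\lambda)\|\le C\lambda/\mu\quad(\lambda,\mu>0).
\end{equation}
Moreover, for $\lambda\in\Sigma_{\pi-\theta}$ we have
\begin{equation}\label{complex}
 T(\lambda)=T(|\lambda|)M(\lambda)=M(\lambda)T(|\lambda|)
\end{equation}
with the uniformly bounded operators $M(\lambda):=\frac\lambda{|\lambda|}(|\lambda|+A)(\lambda+A)^{-1}$.

\emph{Step 1: $\omega$ decays like a power.} Let $s\ge2^m$, $t\ge1$, $\lambda>0$ and $\mu:=t\lambda$. In the product $E(s\mu)T(\mu)T(\lambda)$ we insert
\[
 1=E(\mu)+\sum_{l\ge1}E'(2^{1-l}\mu)E(2^{-l}\mu)
\]
between $T(\mu)$ and $T(\lambda)$. The norm of $E(s\mu)T(\mu)E'(2^{1-l}\mu)$ is at most $\omega(s)$. By \eqref{S2} we may replace $T(\mu)$ in this product by $G(\mu)$, so by \eqref{G1} the norm is also at most $C2^{-l/m}$. Together with \eqref{resid} this yields
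\[
 \omega(st)\le\frac Ct+\sum_{l\ge0}c_l(s)\,\omega(2^{-l}t),\qquad c_l(s):=\min\{\omega(s),C2^{-l/m}\}.
\]
By \eqref{N} and dominated convergence we can fix $s$ such that $\sum_lc_l(s)2^{l/(2m)}\le\frac14$. Then we choose $0<\epsilon\le\frac1{2m}$ with $s^\epsilon\le2$.

As $\omega$ is bounded, $K(\tau):=\sup_{0<t\le\tau}t^\epsilon\omega(t)$ is finite. For $s\le st\le\tau$ we get
\[
 (st)^\epsilon\omega(st)\le2C+2\sum_{l\ge0}c_l(s)2^{l\epsilon}K(\tau)\le2C+\tfrac12K(\tau).
\]
Hence $K(\tau)\le\max\{K(s),4C\}$ for all $\tau$, that is, $\omega(t)\le Ct^{-\epsilon}$. It follows that
\begin{equation}\label{output}
 \|\Pi_kG(\lambda)\|\le C\kappa_\epsilon(2^{-k}|\lambda|)\quad(\lambda\in\Sigma_{\pi-\theta},\ k\in\Z).
\end{equation}
Indeed, for $2^k\ge|\lambda|$ we combine the bound for $\omega$ with \eqref{complex} and \eqref{S1}, and for $2^k<|\lambda|$ we use \eqref{G1}.

\emph{Step 2: $\omega^*(t):=\sup_{\lambda>0}\|T(\lambda)E(t\lambda)\|$ tends to zero.} Let $L\in\N$ and $\lambda>0$. By \eqref{output} and \eqref{kappa},
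\[
 \Big\|\sum_{l=1}^LG(2^l\lambda)\Big\|^p\le C\sum_{k\in\Z}\Big(\sum_{l=1}^L\kappa_\epsilon(2^{l-k}\lambda)\Big)^p\le C\sum_{l=1}^L\sum_{k\in\Z}\kappa_\epsilon(2^{l-k}\lambda)\le CL.
\]
By \eqref{S1} we have $\|\sum_{l=1}^LS(2^l\lambda)E(t\lambda)\|\le C2^L/t$. Finally, since the resolvents commute, \eqref{resid} gives
\[
 \Big\|T(\lambda)-T(\lambda)\,\frac1L\sum_{l=1}^LT(2^l\lambda)\Big\|\le\frac CL.
\]
We multiply from the right by $E(t\lambda)$ and obtain
\[
 \omega^*(t)\le C\big(L^{-1}+L^{1/p-1}+2^L/t\big).
\]
Now let first $t\to\infty$ and then $L\to\infty$. As $p>1$, the claim follows.

\emph{Step 3.} The assumptions \eqref{S1}--\eqref{G1}, as well as \eqref{resid} and \eqref{complex}, remain valid if the order of the factors in every product is reversed. By Step~2 the same is true of \eqref{N}. Step~1 with reversed products therefore gives $\omega^*(t)\le Ct^{-\epsilon}$ and $\|G(\lambda)\Pi_k\|\le C\kappa_\epsilon(2^{-k}|\lambda|)$, possibly with a smaller $\epsilon$.
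\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Boundary value problems in arbitrary open sets}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

From now on we assume that $d\colon\Omega\to(0,\infty)$ satisfies
\[
 |d(x)-d(y)|\le|x-y|,\qquad d(x)\le\dist(x,\partial\Omega)\quad(x,y\in\Omega).
\]
We write $D=-i\nabla$, $\|\cdot\|_U$ for the norm of $L^p(U,F)$, and $\nabla^ku$ for the collection of all derivatives of order $k$. We consider
\begin{equation}\label{operator}
 \cA=\sum_{|\alpha|\le m}a_\alpha(x)D^\alpha+\Lambda,\qquad\|a_\alpha(x)\|\le Cd(x)^{|\alpha|-m},
\end{equation}
with strongly measurable $a_\alpha\colon\Omega\to\cL(F)$. Its principal symbol is $a(x,\xi):=\sum_{|\alpha|=m}a_\alpha(x)\xi^\alpha$. Here $\Lambda$ is a closed, densely defined operator in $F$; except in Theorem~\ref{opvalued}, all our applications have $\Lambda=0$. We set
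\[
 \W(U):=W^{m,p}(U,F)\cap L^p(U,D(\Lambda)).
\]

\begin{definition}
A realization of $\cA$ is a closed operator $A$ in $L^p(\Omega,F)$ such that $D(A)\subset\W_{loc}(\Omega)$, $Au=\cA u$ for $u\in D(A)$, and $D(A)$ contains all functions in $\W(\Omega)$ with compact support in $\Omega$.
\end{definition}

If $\Lambda=0$, the last requirement follows from $C_c^\infty(\Omega,F)\subset D(A)$ by mollification and closedness.

We fix a Whitney covering of $\Omega$. Choose a maximal family of points $x_j\in\Omega$ such that the balls $B(x_j,d_j/64)$ are disjoint, where $d_j:=d(x_j)$. Then the balls $B(x_j,d_j/16)$ cover $\Omega$. Put
\[
 U_j:=B(x_j,d_j/8),\qquad U_j^*:=B(x_j,d_j/4).
\]
Any two values of $d$ in $U_j^*$ have ratio less than $2$. By comparing volumes, one sees that the balls $U_j^*$ are locally finite and have bounded overlap. Consequently,
\begin{equation}\label{overlap}
 \sum_j\|g\|_{U_j^*}^p\le C\|g\|^p,\qquad\Big\|\sum_jg_j\Big\|^p\le C\sum_j\|g_j\|^p
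\end{equation}
if $g_j$ vanishes outside $U_j^*$. We choose real functions $\varphi_j\in C_c^\infty(U_j)$ with $\sum_j\varphi_j^2=1$ and $|\nabla^k\varphi_j|\le Cd_j^{-k}$ for $k\le m$.

We will also use the standard interpolation inequality
\begin{equation}\label{interpolation}
 \|\nabla^ku\|_U\le C\big(h^{m-k}\|\nabla^mu\|_U+h^{-k}\|u\|_U\big)\quad(0\le k\le m).
\end{equation}
It holds for $U=\R^n$ and all $h>0$, and uniformly for all balls $U$ of radius at least $h$. It also holds for a bounded Lipschitz domain $U$ and $0<h\le1$.

\begin{definition}\label{models}
Let $\phi\in[0,\pi)$. Operators $A_j=\sum_{|\alpha|\le m}a_{j,\alpha}(x)D^\alpha+\Lambda$ in $L^p(\R^n,F)$ with domain $\W(\R^n)$ are called local models of angle $\phi$ for $\cA$ if the following holds with constants independent of $j$:
\begin{itemize}
\item[(i)] $\|a_{j,\alpha}\|_\infty\le Cd_j^{|\alpha|-m}$ for $|\alpha|\le m$, and $a_{j,\alpha}=a_\alpha$ in $U_j^*$ for $|\alpha|=m$.
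\item[(ii)] For $\theta>\phi$ and $\lambda\in\Sigma_{\pi-\theta}$ the operator $\lambda+A_j$ is bijective, and
\begin{equation}\label{modelest}
 (|\lambda|+d_j^{-m})\|v\|+\|\nabla^mv\|\le C_\theta\|(\lambda+A_j)v\|\quad(v\in\W(\R^n)).
\end{equation}
\end{itemize}
\end{definition}

Note that this notion does not involve the boundary conditions.

\begin{lemma}\label{interior}
If $\cA$ has local models, then
\[
 \|\nabla^mu\|_{U_j}\le C\big(\|\cA u\|_{U_j^*}+d_j^{-m}\|u\|_{U_j^*}\big)\quad(u\in\W_{loc}(\Omega)).
\]
\end{lemma}

\begin{proof}
Write $B_s:=B(x_j,s)$ and $r:=d_j/4$. For $r/2\le s<r$ put $\tau:=(r-s)/2$. Choose $\zeta\in C_c^\infty(B_{s+\tau})$ with $\zeta=1$ in $B_s$ and $|\nabla^k\zeta|\le C\tau^{-k}$. In $A_j\zeta u-\zeta\cA u$ the terms of order $m$ and the terms containing $\Lambda$ cancel. We apply \eqref{modelest} with $\lambda\to0$ to $\zeta u$, and then \eqref{interpolation} with $h=\eta\tau$, where $0<\eta<1$. This gives
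\begin{align*}
 \|\nabla^mu\|_{B_s}&\le C\|\cA u\|_{B_r}+C\sum_{k<m}\tau^{k-m}\|\nabla^ku\|_{B_{s+\tau}}\\
 &\le C\|\cA u\|_{B_r}+C\eta\|\nabla^mu\|_{B_{s+\tau}}+C_\eta\tau^{-m}\|u\|_{B_r}.
\end{align*}
Since $r-(s+\tau)=\tau$, the finite number $M:=\sup_{r/2\le s<r}(r-s)^m\|\nabla^mu\|_{B_s}$ satisfies
\[
 M\le Cr^m\|\cA u\|_{B_r}+C\eta M+C_\eta\|u\|_{B_r}.
\]
For small $\eta$ the middle term can be absorbed. The choice $s=r/2$ gives the assertion.
\end{proof}

\begin{theorem}\label{comparison}
Let $A$ be a sectorial realization of $\cA$ which satisfies \eqref{N}, and let $A_j$ be local models of angle $\phi\ge\phi_A$.

a) If $\sup_j\cR(\{\lambda(\lambda+A_j)^{-1}:\lambda\in\Sigma_{\pi-\theta}\})<\infty$ for all $\theta>\phi$, then $A$ is $\cR$-sectorial with $\phi_A^\cR\le\phi$.

b) If $\sup_j\|h(A_j)\|\le C_\psi\|h\|_\infty$ for all $\psi>\phi$ and $h\in H_0^\infty(\Sigma_\psi)$, then $A$ has a bounded $H^\infty$-calculus with $\phi_A^\infty\le\phi$.
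\end{theorem}

\begin{proof}
Let $\theta>\phi$. For $\lambda\in\Sigma_{\pi-\theta}$ we set
\[
 S(\lambda):=\sum_j\varphi_j\,\lambda(\lambda+A_j)^{-1}\varphi_j,\qquad G(\lambda):=T(\lambda)-S(\lambda).
\]
By \eqref{overlap} and \eqref{modelest}, both functions are bounded and holomorphic. We check the assumptions of Proposition~\ref{localization}.

Only indices with $d_j\le2\mu^{-1/m}$ contribute to $E(\mu)S(\lambda)$ and $S(\lambda)E(\mu)$. As $\|\lambda(\lambda+A_j)^{-1}\|\le C|\lambda|d_j^m$, this proves \eqref{S1}. No ball $U_j$ meets both $\{d>\mu^{-1/m}\}$ and $\{d\le\frac12\mu^{-1/m}\}$, which proves \eqref{S2}.

In the proof of \eqref{G1} we may assume $\mu\le16^{-m}|\lambda|$, because $G$ is bounded. Let $I$ be the set of all $j$ for which $U_j$ meets $\{d>\mu^{-1/m}\}$, and put $r:=|\lambda|^{-1/m}$. For $j\in I$ we have
\[
 r/d_j\le2(\mu/|\lambda|)^{1/m}\le\tfrac18.
\]
The differential operators $K_j:=\cA\varphi_j-\varphi_jA_j$ and $K_j':=A_j\varphi_j-\varphi_j\cA$ have order at most $m-1$ and do not contain $\Lambda$. Their coefficients of order $k$ are supported in $U_j$ and bounded by $Cd_j^{k-m}$. So \eqref{interpolation} with $h=r$ yields
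\begin{equation}\label{commutator}
 \|K_jv\|+\|K_j'v\|\le C(\mu/|\lambda|)^{1/m}\big(\|\nabla^mv\|_{U_j}+|\lambda|\|v\|_{U_j}\big)\quad(j\in I).
\end{equation}

Let first $f=E'(\mu)f$ have compact support in $\Omega$, and set $v_j:=(\lambda+A_j)^{-1}\varphi_jf$. Only finitely many $v_j$ are nonzero, and their indices lie in $I$. We have $\varphi_jv_j\in D(A)$ and
\[
 (\lambda+A)\sum_j\varphi_jv_j=f+\sum_jK_jv_j,\qquad\text{hence}\qquad G(\lambda)f=-T(\lambda)\sum_jK_jv_j.
\]
By \eqref{commutator}, \eqref{modelest} and \eqref{overlap}, we get $\|G(\lambda)f\|\le C(\mu/|\lambda|)^{1/m}\|f\|$. By density, this is the estimate for $G(\lambda)E'(\mu)$.

Now let $f$ be arbitrary and $u:=(\lambda+A)^{-1}f$. Then $(\lambda+A_j)\varphi_ju=\varphi_jf+K_j'u$, and therefore
\[
 E'(\mu)G(\lambda)f=E'(\mu)\sum_{j\in I}\varphi_j\,\lambda(\lambda+A_j)^{-1}K_j'u.
\]
By \eqref{commutator} and Lemma~\ref{interior},
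\[
 \|K_j'u\|\le C(\mu/|\lambda|)^{1/m}\big(\|Au\|_{U_j^*}+|\lambda|\|u\|_{U_j^*}\big)\quad(j\in I).
\]
Since $\|Au\|+|\lambda|\|u\|\le C\|f\|$, the estimate for $E'(\mu)G(\lambda)$ follows from \eqref{overlap}.

Thus Proposition~\ref{localization} applies, and $G$ has both properties stated in Lemma~\ref{layer}.

a) By \eqref{overlap} and Fubini's theorem, the $\cR$-bound of $S(\Sigma_{\pi-\theta})$ is at most a constant times the supremum of the $\cR$-bounds of the models. By Lemma~\ref{layer} b), $T=S+G$ is $\cR$-bounded in every smaller sector. As $\theta>\phi$ was arbitrary, a) follows.

b) Given $\psi>\phi$, we choose $\phi<\theta<\vartheta<\psi$. Since $z(z-A)^{-1}=T(-z)$, formula \eqref{dunford} becomes
\[
 h(A)=\sum_j\varphi_j\,h(A_j)\varphi_j+\frac1{2\pi i}\int_{\partial\Sigma_\vartheta}h(z)G(-z)\,\frac{dz}z.
\]
The first term is bounded by $C\|h\|_\infty$ by \eqref{overlap}, and the second by Lemma~\ref{layer}~a).
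\end{proof}

Local models are provided by the following results in the whole space.

\begin{theorem}\label{wholespace}
Let $m$ be even, and let $B=\sum_{|\alpha|=m}b_\alpha(x)D^\alpha$ act in $L^p(\R^n,F)$ with domain $W^{m,p}(\R^n,F)$, where the $b_\alpha\colon\R^n\to\cL(F)$ are bounded and uniformly continuous. Let $0\le\phi_0<\phi<\pi$. Assume that for $x\in\R^n$ and $|\xi|=1$ the symbol $b(x,\xi)$ has spectrum in $\overline\Sigma_{\phi_0}$ and a uniformly bounded inverse. In each of the following cases $B+\delta$ is invertible and sectorial for large $\delta$, and it has the stated property.

a) {\rm(\cite{DS})} If $\dim F<\infty$, it has a bounded $H^\infty$-calculus of angle at most $\phi$.

b) {\rm(\cite[Theorem~5.7]{DHP})} If $F$ is a UMD space and the $b_\alpha$ are constant outside a compact set, it is $\cR$-sectorial of angle at most $\phi$.

c) {\rm(\cite[Theorem~5.5]{DHP})} If $F$ is a UMD space and the $b_\alpha$ are constant, it has a bounded $H^\infty$-calculus of angle at most $\phi$.
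\end{theorem}

The condition on the spectrum of the symbol is a consequence of sectoriality.

\begin{lemma}\label{symbol}
Let $\Lambda=0$, let the top-order coefficients of $\cA$ be continuous in $\Omega$, and let $A$ be a sectorial realization.

a) The spectrum of $a(x,\xi)$ lies in $\overline\Sigma_{\phi_A}$ for all $x\in\Omega$ and $\xi\in\R^n$.

b) If $\|\nabla^mu\|\le C\|Au\|$ for $u\in C_c^\infty(\Omega,F)$, then $a(x,\xi)$ has a uniformly bounded inverse for $x\in\Omega$ and $|\xi|=1$. If in addition $\phi_A<\frac\pi2$, then $m$ is even.

Both statements extend to $x\in\overline\Omega$ if the top-order coefficients are continuous there.
\end{lemma}

\begin{proof}
Let $\lambda\in\Sigma_{\pi-\phi_A}$, $\chi\in C_c^\infty(\Omega)$ and $w\in F$. We insert $u=e^{it\xi\cdot x}\chi(x)w$ into $t^m\|u\|\le C_\lambda\|(t^m\lambda+A)u\|$, divide by $t^m$ and let $t\to\infty$. Then we shrink the support of $\chi$ to a point and find
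\[
 \|w\|\le C_\lambda\|(\lambda+a(x,\xi))w\|.
\]
Boundary points of the spectrum are approximate eigenvalues. Hence the connected unbounded set $-\Sigma_{\pi-\phi_A}$ does not meet the spectrum, which is a).

In b) the same test functions give $\|w\|\le C\|a(x,\xi)w\|$ for $|\xi|=1$. By a), zero is not an interior point of the spectrum, so $a(x,\xi)$ is invertible. If $\phi_A<\frac\pi2$, then $a(x,-\xi)=(-1)^ma(x,\xi)$ forces $m$ to be even. Both inequalities for $w$ extend to $\overline\Omega$ by continuity.
\end{proof}

\begin{theorem}\label{general}
Let $\Omega\subset\R^n$ be open, $\dim F<\infty$, and $m$ even. Let $\cA$ be given by \eqref{operator} with $\Lambda=0$, and assume that
\begin{itemize}
\item[(i)] $a(x,\xi)$ has a uniformly bounded inverse for $x\in\Omega$ and $|\xi|=1$,
\item[(ii)] for $|\alpha|=m$ we have $\|a_\alpha(x)-a_\alpha(y)\|\to0$ uniformly as $|x-y|/d(x)\to0$.
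\end{itemize}
Then every sectorial realization $A$ which satisfies \eqref{N} has a bounded $H^\infty$-calculus, and $\phi_A^\infty=\phi_A$.
\end{theorem}

\begin{proof}
We place rescaled copies of all Whitney balls side by side and apply Theorem~\ref{wholespace} to one operator containing all of them. Let $z_j:=(2j,0,\dots,0)$. Let $\chi\in C_c(B(0,\frac12))$ satisfy $0\le\chi\le1$ and $\chi=1$ in $B(0,\frac14)$. Define
\[
 b(z,\xi):=\sum_j\chi(z-z_j)\,a\big(x_j+d_j(z-z_j),\xi\big)+\Big(1-\sum_j\chi(z-z_j)\Big)|\xi|^m.
\]
The coefficients of $b$ are bounded, and by (ii) they are uniformly continuous. For $|\xi|=1$ each eigenvalue of $b(z,\xi)$ is a convex combination of $1$ and an eigenvalue of some $a(x,\xi)$. By (i) and Lemma~\ref{symbol} a), these numbers lie in a compact subset of $\overline\Sigma_{\phi_A}\setminus\{0\}$. By Cramer's rule, $b(z,\xi)^{-1}$ is uniformly bounded.

Let $\phi>\phi_A$. By Theorem~\ref{wholespace} a) there is a $\delta$ such that $B+\delta$ is invertible and has a bounded $H^\infty$-calculus of angle at most $\phi$. In particular, for $\theta>\phi$,
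\[
 (|\lambda|+1)\|v\|+\|\nabla^mv\|\le C_\theta\|(\lambda+B+\delta)v\|\quad(\lambda\in\Sigma_{\pi-\theta}).
\]
We set $(\Phi_jv)(z):=v(x_j+d_j(z-z_j))$ and
\[
 A_j:=d_j^{-m}\Phi_j^{-1}(B+\delta)\Phi_j.
\]
Each $\Phi_j$ is a multiple of an isometry of $L^p(\R^n,F)$. Hence the $A_j$ are local models of angle $\phi$, and they have the same $H^\infty$-bounds as $B+\delta$. Theorem~\ref{comparison} b) gives $\phi_A^\infty\le\phi$, and $\phi>\phi_A$ was arbitrary.
\end{proof}

\begin{remark}
a) Condition \eqref{N} follows from a Hardy inequality of arbitrarily small order. Indeed,\[
 \|d^{-s}(\lambda+A)^{-1}\|\le C\lambda^{s/m-1}\quad(\lambda>0)
\]
for some $s>0$ implies $\omega(t)\le Ct^{-s/m}$.

b) Assumption (ii) holds if $|\nabla a_\alpha|\le C/d$. So the top-order coefficients may oscillate at the boundary, or jump across interfaces which are counted as part of $\partial\Omega$. The lower-order terms may have the critical singularities allowed in \eqref{operator}.

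c) Let $w>0$ be smooth with $|\nabla^kw|\le Cwd^{-k}$ for $k\le m$. Conjugation with $w$ preserves \eqref{operator} and the principal symbol. Therefore Theorem~\ref{general} also holds in the weighted space $L^p(\Omega,w^p\,dx,F)$. This covers arbitrary powers of the distance to an edge or a vertex.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Maximal regularity in cylinders, Lipschitz domains and cones}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section $d(x):=\dist(x,\partial\Omega)$. Finite products of bounded Lipschitz domains, in particular cubes and finite cylinders, are again bounded Lipschitz domains. In such domains \eqref{N} follows from a gradient estimate.

\begin{lemma}\label{lipschitz}
Let $A$ be sectorial in $L^p(\Omega,F)$. Then \eqref{N} holds in each of the following cases.

a) $\Omega$ is the domain above the graph of a Lipschitz function on $\R^{n-1}$, and $\|\nabla(\lambda+A)^{-1}\|\le C\lambda^{1/m-1}$ for $\lambda>0$.

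b) $\Omega$ is a bounded Lipschitz domain, and $\|(\lambda+A)^{-1}\|_{L^p\to W^{1,p}}\le C\lambda^{1/m-1}$ for $\lambda>0$.

c) $\Omega$ is a bounded Lipschitz domain, $A$ is invertible, and $D(A)\subset W^{m,p}(\Omega,F)$.
\end{lemma}

\begin{proof}
For $v\in W^{1,p}((0,\infty),F)$ we have $\|v\|_\infty^p\le p\|v\|_p^{p-1}\|v'\|_p$. Above a Lipschitz graph, $d$ is comparable to the vertical distance from the boundary. Applying the inequality on vertical lines and using H\"older's inequality, we obtain
\[
 \|u\|_{\{d\le\tau\}}^p\le C\tau\|u\|^{p-1}\|\nabla u\|\quad(\tau>0).
\]
By a partition of unity, the same holds in a bounded Lipschitz domain with $\|u\|_{W^{1,p}}$ in place of $\|\nabla u\|$. We take $u=T(\lambda)f$ and $\tau=(t\lambda)^{-1/m}$. In cases a) and b) this gives $\omega(t)\le Ct^{-1/(mp)}$.

In case c), the closed graph theorem yields $\|u\|_{W^{m,p}}\le C\|Au\|$. For $u=(\lambda+A)^{-1}f$ we get from \eqref{interpolation}
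\[
 \|u\|_{W^{1,p}}\le C\|u\|^{1-1/m}\|u\|_{W^{m,p}}^{1/m}\le C\lambda^{1/m-1}\|f\|,
\]
so that b) applies.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Bounded coefficients}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

If $\Omega$ is bounded, then so is $d$, and bounded coefficients satisfy \eqref{operator}. In this situation one operator in $\R^n$ provides all local models.

\begin{lemma}\label{global}
Let $d$ be bounded. Let $A_0=\sum_{|\alpha|\le m}b_\alpha(x)D^\alpha+\Lambda$ with domain $\W(\R^n)$ have bounded coefficients, with $b_\alpha=a_\alpha$ in $\Omega$ for $|\alpha|=m$. Assume that $A_0$ is invertible and $\cR$-sectorial. Then every sectorial realization $A$ of $\cA$ which satisfies \eqref{N} is $\cR$-sectorial, and $\phi_A^\cR\le\max\{\phi_A,\phi_{A_0}^\cR\}$.
\end{lemma}

\begin{proof}
Put $A_j:=A_0+d_j^{-m}$. If $\lambda\in\Sigma_{\pi-\theta}$, then $\lambda+d_j^{-m}$ lies in the same sector and has modulus at least $c_\theta(|\lambda|+d_j^{-m})$. Moreover, $\|\nabla^mv\|\le C\|A_0v\|$ by the closed graph theorem. Hence the $A_j$ are local models of every angle $\phi\ge\phi_{A_0}^\cR$. By the contraction principle they satisfy the assumption of Theorem~\ref{comparison} a).
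\end{proof}

\begin{theorem}\label{main}
Let $\Omega$ be a bounded Lipschitz domain, $F$ a UMD space, and $1<p<\infty$. Let $\cA=\sum_{|\alpha|\le m}a_\alpha(x)D^\alpha$ have coefficients in $L^\infty(\Omega,\cL(F))$, with $a_\alpha\in C(\overline\Omega,\cL(F))$ for $|\alpha|=m$. Let $\cD$ be any linear space with
\[
 C_c^\infty(\Omega,F)\subset\cD\subset W^{m,p}(\Omega,F),
\]
and let $A$ be the operator $\cA$ in $L^p(\Omega,F)$ with domain $\cD$. Then the following assertions are equivalent:
\begin{itemize}
\item[(i)] $-A$ generates an analytic semigroup.
\item[(ii)] $A$ has maximal regularity.
\end{itemize}
If $\dim F<\infty$, they are also equivalent to
\begin{itemize}
\item[(iii)] $A+\delta$ has a bounded $H^\infty$-calculus of angle less than $\frac\pi2$ for some $\delta\ge0$.
\end{itemize}
\end{theorem}

\begin{proof}
(iii) $\Rightarrow$ (ii) $\Rightarrow$ (i): This is Theorem~\ref{known}.

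Now assume (i). After adding a constant to $\cA$, we may suppose that $A$ is invertible and sectorial with $\phi_A<\frac\pi2$. Then $A$ is a realization, and it satisfies \eqref{N} by Lemma~\ref{lipschitz} c). By the closed graph theorem and Lemma~\ref{symbol}, $m$ is even, and for $x\in\overline\Omega$ and $|\xi|=1$ the spectrum of $a(x,\xi)$ lies in $\overline\Sigma_{\phi_A}\setminus\{0\}$.

(i) $\Rightarrow$ (iii): If $\dim F<\infty$, all assumptions of Theorem~\ref{general} are satisfied.

(i) $\Rightarrow$ (ii): We extend the top-order coefficients continuously to $\R^n$ and fix $\phi_0\in(\phi_A,\frac\pi2)$. By upper semicontinuity of the spectrum and compactness, there is a neighbourhood $U$ of $\overline\Omega$ such that the spectrum of $a(x,\xi)$ lies in $\Sigma_{\phi_0}$ for $x\in U$ and $|\xi|=1$. Choose $\chi\in C_c(U)$ with $0\le\chi\le1$ and $\chi=1$ in $\Omega$. The symbol
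\[
 b(x,\xi):=\chi(x)a(x,\xi)+(1-\chi(x))|\xi|^m
\]
satisfies the assumptions of Theorem~\ref{wholespace} b). So for large $\delta$ the operator $A_0:=B+\delta$ is invertible and $\cR$-sectorial of angle less than $\frac\pi2$. Lemma~\ref{global} gives $\phi_A^\cR<\frac\pi2$, and (ii) follows from Theorem~\ref{known} b).
\end{proof}

The conclusion is of interest already in smooth domains. Under the hypotheses of \cite[Theorem~8.2]{DHP} (continuous top-order coefficients, parameter-ellipticity of angle $\phi_0$, and the Lopatinskii--Shapiro condition), the realization $A_B$ has its domain in $W^{m,p}$, and for every $\phi>\phi_0$ a shift of $A_B$ is sectorial of angle at most $\phi$.

\begin{corollary}\label{dhp}
In this situation, let $\Omega$ and the coefficients be bounded and $\dim F<\infty$. Then for every $\phi>\phi_0$ there is a $\delta\ge0$ such that $A_B+\delta$ has a bounded $H^\infty$-calculus of angle at most $\phi$.
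\end{corollary}

\begin{proof}
For large $\delta$ the operator $A_B+\delta$ is invertible, so Lemma~\ref{lipschitz} c) and Theorem~\ref{general} apply.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Unbounded operator coefficients}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

For $\Omega=(0,2\pi)^n$, the next theorem concerns the operator $P(D)+Q(D)\Lambda$ of \cite{DN} in the case $Q=1$, now with arbitrary boundary conditions. If $F=L^p(V)$ and $\Lambda$ is a boundary value problem in $V$, it is a statement about the cylinder $\Omega\times V$.

\begin{theorem}\label{opvalued}
Let $\Omega$ be a bounded Lipschitz domain, and let $-\Lambda$ generate an analytic semigroup in the UMD space $F$. Let $P$ be a complex polynomial of degree $m$ whose principal part satisfies $\Re P^\#(\xi)>0$ for $\xi\in\R^n\setminus\{0\}$. Let $A$ be any realization of $P(D)+\Lambda$ with $D(A)\subset W^{m,p}(\Omega,F)$. Then the following assertions are equivalent:
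\begin{itemize}
\item[(i)] $A$ has maximal regularity.
\item[(ii)] $-A$ generates an analytic semigroup, and $\Lambda$ has maximal regularity.
\end{itemize}
\end{theorem}

\begin{proof}
(ii) $\Rightarrow$ (i): Note that $m$ is even. Let $\delta$ be large. In $L^p(\R^n,F)$, the operator $P^\#(D)+\delta$ has a bounded $H^\infty$-calculus of angle less than $\frac\pi2$ by Theorem~\ref{wholespace}~c). The pointwise extension of $\Lambda+\delta$ is $\cR$-sectorial of angle less than $\frac\pi2$ by Theorem~\ref{known} b) and Fubini's theorem. The two operators have commuting resolvents, so their sum $A_0$ is closed on $\W(\R^n)$ by Theorem~\ref{known} c).

The space $\W(\R^n)$ is dense and invariant under the product of the two semigroups. Hence it is a core, and $-A_0$ is the generator of this product. The product is exponentially stable and $\cR$-bounded in a sector, because both factors are. Thus $A_0$ is invertible with $\phi_{A_0}^\cR<\frac\pi2$. Lemma~\ref{lipschitz} c) and Lemma~\ref{global}, applied to a shift of $A$, give (i).

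(i) $\Rightarrow$ (ii): By Theorem~\ref{known}, $-A$ generates an analytic semigroup, and $\lambda(\lambda+A)^{-1}$ is $\cR$-bounded for $\Re\lambda\ge\delta$ if $\delta$ is large. Fix $0\ne\chi\in C_c^\infty(\Omega)$. For $w_j\in D(\Lambda)$ and $\Re\lambda_j\ge\delta$ we have
\[
 (\lambda_j+A)\chi w_j=\chi(\lambda_j+\Lambda)w_j+(P(D)\chi)w_j.
\]
Taking $L^p$-norms with respect to the random signs, we obtain
\[
 \Big\|\sum_j\varepsilon_j\lambda_jw_j\Big\|\le C\Big\|\sum_j\varepsilon_j(\lambda_j+\Lambda)w_j\Big\|+C\Big\|\sum_j\varepsilon_jw_j\Big\|.
\]
If we increase $\delta$, the last term can be absorbed by the contraction principle. So $\lambda(\lambda+\Lambda)^{-1}$ is $\cR$-bounded for $\Re\lambda\ge\delta$, and $\Lambda$ has maximal regularity.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Edges and corners}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

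Let $\Omega$ be the domain above the graph of a positively homogeneous Lipschitz function. Up to rotation, this includes all wedges and the cones $\R^k\times(0,\infty)^{n-k}$, $k<n$, which describe the edges and corners of cubes and cylinders. Here maximal regularity can be characterized without any estimate, as it is in a half-space by the Lopatinskii--Shapiro condition.

\begin{theorem}\label{cone}
Let $\Omega$ be as above, $\dim F<\infty$, and $\cA=\sum_{|\alpha|=m}a_\alpha D^\alpha$ with constant coefficients. Let $\cD$ be a closed subspace of $W^{m,p}(\Omega,F)$ which contains $C_c^\infty(\Omega,F)$ and is invariant under dilations. For the operator $A$ with domain $\cD$, the following assertions are equivalent:
\begin{itemize}
\item[(i)] $\lambda+\cA\colon\cD\to L^p(\Omega,F)$ is bijective whenever $|\lambda|=1$ and $\Re\lambda\ge0$.
\item[(ii)] $A$ has maximal regularity.
\item[(iii)] $A$ has a bounded $H^\infty$-calculus of angle less than $\frac\pi2$.
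\end{itemize}
\end{theorem}

\begin{proof}
For $\Phi_tu:=u(t\,\cdot)$ we have
\begin{equation}\label{scaling}
 (t^m\lambda+A)\Phi_t=t^m\Phi_t(\lambda+A)\quad(t>0).
\end{equation}

(iii) $\Rightarrow$ (ii) $\Rightarrow$ (i): This follows from Theorem~\ref{known} and \eqref{scaling}.

(i) $\Rightarrow$ (iii): The isomorphisms from $\cD$ to $L^p(\Omega,F)$ form an open set on which inversion is continuous. Hence $A$ is closed, and the inverses exist and are uniformly bounded on a slightly larger arc. By \eqref{scaling} there is a $\theta<\frac\pi2$ such that
\[
 \|\nabla^k(\lambda+A)^{-1}\|\le C|\lambda|^{k/m-1}\quad(\lambda\in\Sigma_{\pi-\theta},\ 0\le k\le m).
\]
Letting $\lambda\to0$, we get $\|\nabla^mu\|\le C\|Au\|$. So $A$ is injective, and by reflexivity it has dense range. Thus $A$ is sectorial with $\phi_A<\frac\pi2$. By Lemma~\ref{symbol} b) and Lemma~\ref{lipschitz} a), Theorem~\ref{general} applies.
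\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A boundary value problem without maximal regularity}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section $p\ne2$, $\Sigma:=\Sigma_{3\pi/4}$, and $\T:=\R/2\pi\Z$ carries the normalized measure. Constants may depend on $p$, but on none of the parameters $j,M,L,N$ below. Let $\mathcal P_L\subset L^p(\T)$ be the span of $1,e^{ix},\dots,e^{iLx}$. By the theorem of M.~Riesz, the projections onto intervals of frequencies are uniformly bounded in $L^p(\T)$. The first lemma is a finite-dimensional version of the construction in \cite{KL}.

\begin{lemma}\label{blocks}
For every $j\in\N$ there exist $L\in\N$ and $B\in\cL(\mathcal P_L)$ with $\sigma(B)\subset(0,\infty)$, $\|B\|\le\frac12$, and
\[
 \sup_{\lambda\in\Sigma}\|\lambda(\lambda+B)^{-1}\|\le C,\qquad\cR\big(\{\lambda(\lambda+B)^{-1}:\lambda\in\sigma(B)\}\big)\ge j.
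\]
\end{lemma}

\begin{proof}
Take $M$ disjoint arcs in $\T$ and normalize their characteristic functions in $L^p$ and in $L^{p'}$. Let $g_k$ and $g_k^*$ be the Fej\'er means of degree $\ell$ of these functions. Then $\|g_k\|_p\le1$ and $\|g_k^*\|_{p'}\le1$. For large $\ell$ we also have $\langle g_k,g_k^*\rangle\ge\frac12$ and
\begin{equation}\label{disjoint}
 \tfrac12M^{1/p}\le\Big\|\sum_{k=1}^M\chi_kg_k\Big\|_p\le2M^{1/p}
\end{equation}
for all unimodular functions $\chi_k$.

We put $L:=M(2\ell+2)-1$ and divide $\{0,\dots,L\}$ into $M$ consecutive intervals of $2\ell+2$ points. Let $Q_k$ be the projection onto the $k$-th interval, and let $e_k$ be the character belonging to its last point. Multiplying $g_k$ and $g_k^*$ by one and the same character, we obtain $v_k$ and $v_k^*$ with frequencies in the other $2\ell+1$ points. Define
\[
 Z_kv:=\langle v,v_k^*\rangle e_k\quad\text{if }p>2,\qquad Z_kv:=\langle v,e_k\rangle v_k\quad\text{if }p<2.
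\]
Then $Z_k=Q_kZ_kQ_k$, $Z_k^2=0$ and $\|Z_k\|\le1$. The operator $B:=\sum_k2^k(Q_k+Z_k)$ has the eigenvalues $2^k$, and
\[
 \lambda(\lambda+B)^{-1}=\sum_{k=1}^M\frac\lambda{\lambda+2^k}Q_k-\sum_{k=1}^M\frac{\lambda2^k}{(\lambda+2^k)^2}Z_k.
\]
For $\lambda\in\Sigma$ the first sum is uniformly bounded by summation by parts, and the second by the triangle inequality.

On the range of $Q_k$ we have $2^k(2^k+B)^{-1}=\frac12-\frac14Z_k$. We test with the vectors $v_k$ if $p>2$ and with the vectors $e_k$ if $p<2$. Comparing \eqref{disjoint} with the $L^2$-norm of a sum of the $e_k$, we see that the $\cR$-bound in question is at least $\frac1{16}M^{|1/2-1/p|}-\frac12$. This exceeds $j$ for large $M$. Finally, we replace $B$ by $B/(2\|B\|)$, which changes neither of the two families of operators.
\end{proof}

Next we turn $B$ into a boundary condition. For $N\ge1$ we define $R:=N(1-B)^{1/2}$ by the binomial series, so that $\|R-N\|\le N/2$ and $N^2-R^2=N^2B$. Let $H$ be the operator $N^2-\partial_y^2$ in $L^p((0,1),\mathcal P_L)$, defined on all $W^{2,p}$-functions with
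\[
 u'(0)+Ru(0)=u'(1)+Ru(1)=0.
\]
Let $H^0$ be the same operator with Neumann conditions. We set $\beta:=N^2/\|B^{-1}\|\le N^2$.

\begin{lemma}\label{robin}
For $\lambda\in\Sigma$ we have
\begin{gather}
 \|(\lambda+H)^{-1}\|+\|(\lambda+H^0)^{-1}\|\le C(|\lambda|+\beta)^{-1},\label{robin1}\\
 \|\lambda(\lambda+H)^{-1}-\lambda(\lambda+H^0)^{-1}\|\le CN|\lambda|^{-1/2}.\label{robin2}
\end{gather}
Moreover, $\cR(\{\lambda(\lambda+H)^{-1}:\lambda\in N^2\sigma(B)\})\ge cj$.
\end{lemma}

\begin{proof}
Put $\mu:=\lambda+N^2$, so that $|\mu|\ge c(|\lambda|+N^2)$. Let $\Gamma_\mu$ be the inverse of $\mu-\partial^2$ with Dirichlet conditions. It is the convolution of the odd $2$-periodic extension with $e^{-\sqrt\mu|y|}/(2\sqrt\mu)$. Hence
\begin{equation}\label{dirichlet}
 \|\partial^a\Gamma_\mu\partial^bg\|\le C|\mu|^{(a+b)/2-1}\|g\|\quad(a,b\in\{0,1\})
\end{equation}
for $g\in C_c^\infty((0,1),\mathcal P_L)$. For such $g$ let $w:=\Gamma_\mu(\partial+R)g$ and $v:=g+(\partial-R)w$. Then
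\[
 (\partial+R)v=(\mu-R^2)w,\qquad(\mu-\partial^2)v=(\mu-R^2)g.
\]
The first identity shows that $v$ satisfies the boundary conditions.

Further, $\lambda+H$ is injective. Indeed, if $(\lambda+H)u=0$, then $(\partial+R)u$ solves the homogeneous Dirichlet problem and so vanishes. This gives $0=(\mu-R^2)u=(\lambda+N^2B)u$, hence $u=0$. By density we arrive at
\begin{align*}
 (\lambda+H)^{-1}&=(\lambda+N^2B)^{-1}\big(1+(\partial-R)\Gamma_\mu(\partial+R)\big),\\
 (\lambda+H^0)^{-1}&=(\lambda+N^2)^{-1}\big(1+\partial\Gamma_\mu\partial\big),
\end{align*}
where the second formula is the same computation with $R=0$.

By \eqref{dirichlet}, the two right-hand factors are uniformly bounded and differ by at most $CN|\mu|^{-1/2}$. By Lemma~\ref{blocks}, $\|(\lambda+N^2B)^{-1}\|\le C\min\{|\lambda|^{-1},\beta^{-1}\}$. This proves \eqref{robin1}, and thereby \eqref{robin2} for $|\lambda|\le N^2$. For $|\lambda|\ge N^2$ we use in addition that $\lambda(\lambda+N^2B)^{-1}$ and $\lambda(\lambda+N^2)^{-1}$ differ from the identity by at most $CN^2/|\lambda|$.

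Finally, for $z\in\mathcal P_L$ let $(Jz)(y):=e^{-yR}z$. Then $Jz\in D(H)$ and $HJz=JN^2Bz$. From $\|R-N\|\le N/2$ we get $c\|z\|\le N^{1/p}\|Jz\|\le C\|z\|$. So the lower $\cR$-bound follows from Lemma~\ref{blocks}.
\end{proof}

\begin{theorem}\label{counter}
Let $p\in(1,\infty)\setminus\{2\}$ and $\Omega=(0,2\pi)\times(0,1)$. There is a realization $A$ of $-\Delta$ in $L^p(\Omega)$ with
\[
 C_c^\infty(\Omega)\subset D(A)\subset\bigcap_{s<2}W^{s,p}(\Omega)
\]
such that $-A$ generates a bounded analytic semigroup, but $A$ does not have maximal regularity.
\end{theorem}

\begin{proof}
For each $j$ we take $L_j$ and $B_j$ from Lemma~\ref{blocks} and put $b_j:=\|B_j^{-1}\|$. Let $N_j\in\N$ be large and $\beta_j:=N_j^2/b_j$. Let $P_j$ be the projection in $L^p(\Omega)$ onto the $x$-frequencies $N_j,\dots,N_j+L_j$. Multiplication by $e^{iN_jx}$ identifies $L^p((0,1),\mathcal P_{L_j})$ with the range of $P_j$, and so we obtain operators $H_j$ and $H_j^0$ in this range.

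There, $-\Delta=N_j^2-\partial_y^2+W_j$, where $W_j$ multiplies the frequency $N_j+l$ by $2N_jl+l^2$. For fixed $j$, the norm of $W_j$ grows only linearly in $N_j$, while $\beta_j$ grows quadratically. Given a small constant $\eta>0$, we can therefore choose the $N_j$ inductively such that the frequency intervals are disjoint and
\[
 N_j\ge L_j,\quad N_j\ge(2^jb_j)^j,\quad\beta_{j+1}\ge4N_j^2,\quad(L_j+1)\|W_j\|\le\eta\beta_j.
\]

By \eqref{robin1} and a Neumann series, adding $W_j$ to $H_j$ or $H_j^0$ changes the operator $\lambda(\lambda+\,\cdot\,)^{-1}$ by at most
\[
 \frac{C\|W_j\|}{|\lambda|+\beta_j}\le C\min\Big\{\frac1{L_j+1},\frac{N_j}{|\lambda|^{1/2}}\Big\}.
\]
Hence \eqref{robin1} and \eqref{robin2} remain valid for $H_j+W_j$ and $H_j^0+W_j$. Since $\sigma(B_j)$ has at most $L_j+1$ points, all of which are at least $1/b_j$, we also get
\begin{equation}\label{notR}
 \cR\big(\{\lambda(\lambda+H_j+W_j)^{-1}:\lambda\ge\beta_j\}\big)\ge cj-C.
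\end{equation}

If $u\in L^p(\Omega)$ and $\Delta u\in L^p(\Omega)$ in the sense of distributions on $\T\times(0,1)$, then every Fourier coefficient of $u$ with respect to $x$ belongs to $W^{2,p}(0,1)$. Let $D(A)$ consist of all such $u$ for which $P_ju\in D(H_j)$ for every $j$ and all other Fourier coefficients satisfy Neumann conditions. By interior elliptic regularity, $Au:=-\Delta u$ defines a realization.

Let $A^0$ be the negative Laplacian in $\T\times(0,1)$ with Neumann conditions. By even reflection, $\lambda(\lambda+A^0)^{-1}$ is bounded in $\Sigma$ and $D(A^0)\subset W^{2,p}(\Omega)$. We set
\[
 K_j(\lambda):=\big((\lambda+H_j+W_j)^{-1}-(\lambda+H_j^0+W_j)^{-1}\big)P_j.
\]
By \eqref{robin1} and \eqref{robin2},
\[
 \|\lambda K_j(\lambda)\|\le C\min\big\{|\lambda|/\beta_j,\ 1,\ N_j|\lambda|^{-1/2}\big\}\quad(\lambda\in\Sigma).
\]
As $\beta_j\le N_j^2\le\beta_{j+1}/4$, the sum of these bounds over $j$ is bounded uniformly in $\lambda$. Comparing Fourier coefficients, we see that $\lambda+A$ is bijective with
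\[
 (\lambda+A)^{-1}=(\lambda+A^0)^{-1}+\sum_jK_j(\lambda).
\]
Thus $-A$ generates a bounded analytic semigroup. On the other hand, the part of $A$ in the range of $P_j$ is $H_j+W_j$, and $\beta_j\to\infty$. By \eqref{notR} and Theorem~\ref{known}~b), $A$ does not have maximal regularity.

It remains to prove the regularity of $D(A)$. The function $u:=K_j(1)f$ satisfies $\|u\|\le Cb_jN_j^{-2}\|f\|$ and $\partial_y^2u=u-\partial_x^2u$. Its $x$-frequencies lie in $[N_j,2N_j]$. By Bernstein's inequality and interpolation in $y$, we get $\|u\|_{W^{2,p}}\le CN_j^2\|u\|$. For $0<s<2$ it follows that
\[
 \|K_j(1)f\|_{W^{s,p}}\le C_sb_jN_j^{s-2}\|f\|.
\]
If $j\ge1/(2-s)$, the right-hand side is at most $C_s2^{-j}\|f\|$. Hence $(1+A)^{-1}$ maps $L^p(\Omega)$ into $W^{s,p}(\Omega)$.
\end{proof}

\begin{remark}
The operator $A+1$ satisfies all assumptions of Theorem~\ref{general} except \eqref{N}, so this condition cannot be omitted there. It fails because on the $j$-th block the resolvent is still large on a layer of width $1/N_j$ at $\lambda=\beta_j$, and $\beta_j^{-1/2}$ is much larger than this width.
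\end{remark}

\end{document}
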